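\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{assumption}[equation]{Assumption}
\newtheorem{cria}[equation]{Criteria}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{defns}[equation]{Definitions}
\newtheorem{rem}[equation]{Remark}
\newtheorem{rems}[equation]{Remarks}
\newtheorem{exa}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\C P}
\newcommand{\hN}{\widehat{N}}
\newcommand{\hH}{\widehat{H}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

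\title[Petrie's conjecture in rank three]
{The equivariant {\em K}-theory and Pontryagin classes of cohomology
projective spaces with $T^3$-symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Cohomology projective space, equivariant K-theory, Petrie's
conjecture, piecewise theta function, torus action}
\subjclass[2020]{Primary: 57S15; Secondary: 55N91, 57R20, 58J26}

\begin{abstract}
We prove that a closed smooth manifold with the integral cohomology
ring of $\CP^n$ has total Pontryagin class $(1+x^2)^{n+1}$ whenever it
admits an effective smooth action of a $3$--dimensional torus. This
establishes Petrie's conjecture for all tori of rank at least three and
in all dimensions; the theorems of Petrie and of Dessai and Wilking
require the rank to grow linearly with $n$. We also show that the
tangential representations differ from those of a linear action by a
single virtual representation. The proofs assemble Laurent polynomials
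at the fixed points into a piecewise theta function, which turns out to
be global. Finally, for tori of rank two, we bound the first Pontryagin
class, reduce the conjecture to a statement about that class, and
verify it for $n\leq 11$. The case of the circle remains open.
\end{abstract}

\maketitle

\section{Introduction}\label{in}

In all that follows, $M$ is a closed smooth manifold whose integral
cohomology ring is $\Z[x]/(x^{n+1})$, with $x$ of degree $2$. We call
it a \emph{cohomology $\CP^n$}, and say that it is \emph{standard} if
its total Pontryagin class is $(1+x^2)^{n+1}$. Our purpose is to show
that a small amount of symmetry, independent of $n$, forces $M$ to be
standard.

For every $n\geq 3$, surgery supplies infinitely many manifolds that
are homotopy equivalent to $\CP^n$ and are distinguished by their
Pontryagin classes. Petrie \cite{pe1} conjectured in 1972 that only the
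standard ones can admit a non-trivial smooth circle action. His
conjecture has been confirmed for $n\leq 4$ by Dejter \cite{dej} and
James \cite{jam}, and for actions with at most four fixed components by
Wang \cite{wan}, Yoshida \cite{yos}, Tsukada and Washiyama \cite{tw},
and Masuda \cite{mas}. Hattori \cite{hat} proved it for actions
preserving a stably complex structure with first Chern class $(n+1)x$.

A second line of enquiry replaces the circle by a torus of rank $r$.
Petrie \cite{pe2} dealt with $r=n$, and Dessai and Wilking \cite{dw}
with $n<4r-1$; theirs is the strongest result for general torus actions
of which we are aware. They proceed by showing that the tangential
representations agree with those of a linear action on $\CP^n$, and
give examples where this fails outside their range. To go further, we
must therefore allow exotic representations. Our main result does so,
and in brief it reads as follows.

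\begin{thm}\label{main1}
Every cohomology $\CP^n$ that admits an effective smooth action of
$T^3$ is standard.
\end{thm}

Theorem \ref{supmain} in Section \ref{plse} is a sharper version, which
also describes the representations. Combining Theorem \ref{main1} with
Sullivan's finiteness theorem \cite{sul} shows that, for each
$n\geq 3$, only finitely many diffeomorphism types of homotopy $\CP^n$
admit an effective action of a compact Lie group of rank at least
three.

Our point of departure is the work of Harada, Holm, Ray and Williams
\cite{hhrw}. Building on \cite{gkm} and \cite{hhh}, they describe an
equivariant $K$-theory class on a divisive weighted projective space as
a family of Laurent polynomials, one for each fixed point, that agree
on the kernels of certain characters. They relate this piecewise
description to cohomology by the Chern character, and explain that it
persists when the formal group law is changed. We apply the same ideas
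to a class $\psi$ of Petrie's, which compares $M$ with a linear
projective space. Its components are products of cyclotomic
polynomials. On passing to an elliptic formal group law they become a
piecewise theta function, and the new phenomenon is that this function
is \emph{global} as soon as $r\geq 2$.

Several of our tools have a history. The integrality of $\psi$ is
essentially due to Petrie \cite{pe1}. Our treatment of torsion points
adapts the rigidity proofs of Bott and Taubes \cite{bt} and Liu
\cite{liu}; see also \cite{ros}. Elliptic genera were brought to bear
on Petrie's conjecture by Dessai \cite{des}, who bounded $p_1(M)$ for
certain actions of $\mathrm{Pin}(2)$. Our final step is modelled on
Kelly's proof of the Sylvester--Gallai theorem \cite{cox}, and on
Motzkin's work in three dimensions \cite{mot}.

That step needs three dimensions, but the others need only two, and
they yield our second result.

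\begin{thm}\label{main2}
Suppose that a cohomology $\CP^n$ admits an effective smooth action of
$T^2$, and has first Pontryagin class $bx^2$. Then $-(n+1)<b\leq n+1$,
and the manifold is standard if and only if $b=n+1$. It is always
standard when $n\leq 11$.
\end{thm}

This is established as Theorem \ref{ranktwo} in Section \ref{rtca}. We
do not settle Petrie's conjecture for the circle, nor for $T^2$ in
general.

Section \ref{cops} records the fixed point data of a torus action on
$M$, and introduces its defects. In Section \ref{eqkt} we use
equivariant $K$-theory to restrict the defects arithmetically. We
construct the piecewise theta function in Section \ref{pitf} and prove
that it is global; Section \ref{rigi} deduces two criteria for $M$ to
be standard. In Section \ref{plse} we apply them to the submanifolds
fixed by subtori of corank two, and obtain Theorem \ref{main1}. The
concluding Section \ref{rtca} concerns $T^2$.

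The following conventions remain in force throughout. We write $T$ for
a compact torus of rank $r$, with cocharacter lattice $N$ and character
lattice $N^*$. A character $w$ is regarded as a linear function of
$u\in N_\C$, as an element of $H^2(BT)$, and as the monomial
$t^w=e^{w(u)}$ in the representation ring $R(T)$. Sums and products
over characters include one member of each non-zero pair $\pm w$. A
\emph{direction} is a rational line through the origin of $N^*_\R$, on
which space we fix a Euclidean metric.

For the cohomology theory of torus actions we refer to \cite{bre} and
\cite{hsi}, and for line bundles on abelian varieties to \cite{bl}.

\section{Cohomology projective space}\label{cops}

In this section we recall the fixed point theory of $M$, and set up
its comparison with a linear model.

Let $T$ act smoothly on $M$ with finite kernel, and suppose that
$n\geq 2$. We orient $M$ by $x^n$. The action lifts to the line bundle
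$\eta$ with first Chern class $x$ \cite{hy}, and we also write $x$ for
the equivariant Chern class of the lift.

We use the following classical facts \cite[Chapter VII]{bre},
\cite{hsi}. Every component of the fixed set of a subtorus is a
cohomology projective space (possibly a point), whose cohomology is
generated by the restriction of $x$. Over distinct components, the
subtorus acts on $\eta$ by distinct characters. So the components $F_a$
of $M^T$ are indexed by a finite set $A\subset N^*$. If
$\dim F_a=2\mu_a-2$, then $\sum\mu_a=n+1$ and
\begin{equation}\label{ring}
H_T^*(M;\Z)\;=\;H^*(BT)[x]/(f),\qquad\text{where}\quad
f\;=\;\prod_{a\in A}(x-a)^{\mu_a}.
\end{equation}
This ring injects into the product of the rings
$H_T^*(F_a;\Z)=H^*(BT)[\xi]/(\xi^{\mu_a})$, where $\xi=x-a$.
Integration over $M$ extracts the coefficient of $x^n$ modulo $f$, so
$\int_M\alpha$ is the sum of the residues of $\alpha\,dx/f$.

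The normal bundle of $F_a$ is a sum of complex bundles of weight $w$
and rank $m_a(w)$. We write its equivariant Chern roots as $w+y$; every
symmetric function of degree $k$ in the roots $y$ of one summand is a
multiple of $\xi^k$.

\begin{lem}\label{euler}
In $H_T^*(F_a)$, we have $\prod(w+y)=\pm\prod_{b\neq a}(x-b)^{\mu_b}$.
\end{lem}
\begin{proof}
The product $g=\prod_{b\neq a}(x-b)^{\mu_b}$ vanishes on every other
component. By localisation, $\int_Mg\xi^k$ therefore equals
$\pm\int_{F_a}\xi^kg/\prod(w+y)$. The former is $0$ for $k<\mu_a-1$ and
$1$ for $k=\mu_a-1$, so $g/\prod(w+y)=\pm1$.
\end{proof}

In particular, the weights at $F_a$ have the same directions as the
differences $b-a$. They span $N^*_\R$ because the kernel is finite, so
$A$ spans $N^*_\R$ affinely.

\begin{defns}\label{defect}
The \emph{defect} at $a\in A$ is the even function on
$N^*\setminus\{0\}$ given by
\[
e_a(w)\;=\;\mu_{a+w}+\mu_{a-w}-m_a(w),
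\]
where $\mu_b=0$ for $b\notin A$. Its restriction to a direction $\ell$
is $e_a^\ell$, and its restriction to the vectors parallel to an affine
subspace $W$ is $e_a^W$. The direction $\ell$ is \emph{exotic at $a$}
if $e_a^\ell\neq0$.
\end{defns}

All defects of a linear action on $\CP^n$ vanish. In general,
$e_a(w)>0$ implies that $A$ contains $a+w$ or $a-w$.

\begin{rem}\label{sections}
Let $W$ be an affine subspace spanned by points of $A$, and let $T_W$
be the subtorus annihilated by the characters parallel to $W$. One
component $M_W$ of its fixed set contains precisely those $F_a$ with
$a\in W$. It is a cohomology projective space, on which $T/T_W$ acts
with finite kernel and with defects $e_a^W$. All our results therefore
apply to $M_W$ whenever $\dim W\geq2$.
\end{rem}

The next normalisation merely doubles all characters, so it involves no
loss of generality.

\begin{assumption}\label{square}
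The actions on $M$ and $\eta$ have been composed with the squaring map
of $T$. In particular, all weights and all elements of $A$ lie in
$2N^*$.
\end{assumption}

Let $\hN=\Z\oplus N$, with coordinates $(x,u)$ and first basis vector
$\epsilon=(1,0)$. Since $n\geq2$, \eqref{ring} identifies $H^4_T(M;\Z)$
with the integral quadratic forms on $\hN$. We require three of these,
namely
\[
C\;=\;\sum_a\mu_a(x-a)^2,\qquad Q\;=\;p_1^T(M),\qquad
D\;=\;C-Q\;=\;\delta x^2+\beta(u)x+\gamma(u).
\]
Thus $p_1(M)=(n+1-\delta)x^2$. Restriction to a point of $F_a$ gives
\begin{equation}\label{forms}
Q(a(u),u)\;=\;\sum_wm_a(w)w(u)^2\qquad\text{and}\qquad
D(a(u),u)\;=\;\sum_we_a(w)w(u)^2.
\end{equation}
So $Q$ is positive definite on each real hyperplane $x=a(u)$.

\section{Equivariant {\em K}-theory}\label{eqkt}

We now convert the defects into Laurent polynomials, and show that an
exotic direction requires points of $A$ at two very different
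distances.

Let $\hH=\C[[x,u]]/(f)$ be the completed equivariant cohomology of $M$,
and let $\pm y_1,\dots,\pm y_n$ be the equivariant formal roots of its
tangent bundle. Every odd power series $\phi(z)=z+\cdots$ determines a
class
\begin{equation}\label{psiphi}
\psi^\phi\;=\;\prod_{a\in A}\Big(\frac{\phi(x-a)}{x-a}\Big)^{\mu_a}\;
\prod_{j=1}^n\frac{y_j}{\phi(y_j)}\quad\text{in }\hH.
\end{equation}
We abbreviate it to $\psi$ when $\phi(z)=2\sinh(z/2)$. The equivariant
$K$-theory of the linear model is
\[
\varLambda\;=\;R(T)[\eta]/(F),\qquad\text{where}\quad
F\;=\;\prod_{a\in A}(\eta-t^a)^{\mu_a}.
\]
The Chern character $\eta\mapsto e^x$ embeds $\varLambda$ in $\hH$. The
elements $1,\eta,\dots,\eta^n$ form a basis for the former over $R(T)$,
and for the latter over $\C[[u]]$.

\begin{prop}\label{conductor}
For every $\theta\in K^0_T(M)$, the class $\psi\ch\theta$ lies in
$\varLambda$.
\end{prop}
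\begin{proof}
Wu's formula gives $w_2(M)\equiv(n+1)x$, so $M$ has a
$\mathrm{Spin}^c$-structure with determinant $\eta^{n+1}$. This is a
double cover of a bundle on which the original torus acts, so
Assumption \ref{square} makes it equivariant. By the equivariant index
theorem \cite{as}, $R(T)$ contains
\[
\int_M\widehat{A}_T(M)\,e^{(n+1)x/2}\ch\theta\;=\;
\sum\Res\frac{\psi\,\ch\theta\;e^{(n+1)x/2}\,dx}
{\prod(2\sinh((x-a)/2))^{\mu_a}}\;=\;
t^{\sum\mu_aa/2}\sum\Res\frac{\psi\,\ch\theta\;\eta^n\,d\eta}{F}.
\]
The last sum is the coefficient of $\eta^n$ in the expansion of
$\eta^n\psi\ch\theta$ in our basis. Replacing $\theta$ by its products
with powers of $\eta$ shows that the coefficient of $\eta^n$ in
$\eta^k\psi\ch\theta$ lies in $R(T)$ for every $k$. Taking
$k=0,\dots,n$ in turn, we find that all coefficients of
$\psi\ch\theta$ lie in $R(T)$.
\end{proof}

\begin{cor}\label{even}
The integer $\delta$ is divisible by $24$. The symmetric bilinear form
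$B$ with $B(z,z)=D(z)$ is integral and even on $\hN$.
\end{cor}
\begin{proof}
At $u=0$ the class $\psi=1+\delta x^2/24+\cdots$ is an integral
polynomial in $\eta-1$, whose quadratic coefficient is $\delta/24$. The
forms $\beta$ and $\gamma$ are divisible by $2$ by Assumption
\ref{square}.
\end{proof}

Setting $\eta=t^a$ in $\psi$ gives Laurent polynomials $\psi_a$, which
satisfy congruences of the type studied in \cite{hhrw}: $\psi_a-\psi_b$
is divisible by $t^a-t^b$. By Lemma \ref{euler},
\begin{equation}\label{psia}
\psi_a\;=\;\pm\prod_w(t^{w/2}-t^{-w/2})^{e_a(w)}\qquad\text{and}\qquad
\psi_a(1)=1.
\end{equation}
For any non-zero character $v$, we put $c_a(v)=\sum_{k\geq1}e_a(kv)$.
This function determines $e_a$, by M\"obius inversion.

\begin{prop}\label{cyclo}
Let $v$ be primitive and $m\geq1$. Then $c_a(mv)\geq0$, with equality
whenever $m$ is $1$ or a prime power.
\end{prop}
\begin{proof}
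Let $\Phi_m$ be the $m$th cyclotomic polynomial. The elements
$\Phi_m(t^v)$, with $v$ taken up to sign, are distinct primes of the
factorial ring $R(T)$. By \eqref{psia}, $\psi_a$ is a unit times
$\prod\Phi_m(t^v)^{c_a(mv)}$, so the exponents are non-negative. Since
$\psi_a(1)=1$, a factor can occur only if $\Phi_m(1)=\pm1$. But
$\Phi_1(1)=0$, and $\Phi_m(1)=p$ when $m$ is a power of the prime $p$.
\end{proof}

\begin{exa}\label{petrie}
Before the normalisation of Assumption \ref{square}, Petrie's exotic
circle actions \cite{pe1} have
\[
\psi_a\;=\;(\text{unit})\cdot
\frac{(1-t)(1-t^{pq})}{(1-t^p)(1-t^q)}
\]
at every fixed point, for coprime integers $p,q>1$. So the linear
weights $1$ and $pq$ are replaced by $p$ and $q$. The two discarded
weights have ratio at least $6$.
\end{exa}

A similar disparity occurs in every exotic direction.

\begin{lem}\label{spacing}
Let $\ell$ be exotic at $a$. There are real numbers $s>0$ and
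$R\geq5s$, depending only on $e_a^\ell$, such that the line $a+\ell$
contains points of $A$ at distances $s$ and $R$ from $a$.
\end{lem}
\begin{proof}
Let $v$ be a primitive generator of $\ell$, and write $e(k)=e_a(kv)$
and $c(m)=c_a(mv)$ for positive integers $k$ and $m$. If $\rho$ is the
largest integer with $e(\rho)\neq0$, then $e(\rho)=c(\rho)>0$. It
suffices to find $k<\rho/5$ with $e(k)>0$.

Whenever $G(k)=\sum_{m\mid k}g(m)$, we have
\begin{equation}\label{dual}
\sum_ke(k)G(k)\;=\;\sum_{m\leq\rho}c(m)g(m).
\end{equation}
For $G=1$ and $G=\log$, the function $g$ is supported on $1$ and the
prime powers. So $\sum e(k)\log(5k/\rho)=0$, by Proposition
\ref{cyclo}.

Now take $G(k)=\log^+(5k/\rho)$, where $\log^+=\max(\log,0)$. If
$m\leq\rho$ then $G(m/d)=0$ for $d\geq5$, so M\"obius inversion gives
\[
g(m)\;\geq\;\log^+h-\log^+(h/2)-\log^+(h/3),\qquad
\text{where}\quad h=5m/\rho\leq5.
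\]
The right-hand side equals $0$, $\log h$, $\log2$, and $\log(6/h)$ on
$(0,1]$, $[1,2]$, $[2,3]$, and $[3,5]$ respectively. Hence $g(m)\geq0$
and $g(\rho)>0$, and \eqref{dual} is positive. Subtracting the previous
identity leaves $\sum e(k)\log^+(\rho/5k)>0$, which provides the
required $k$.
\end{proof}

\section{Piecewise theta functions}\label{pitf}

In this section we pass from $K$-theory to its elliptic counterpart. We
first glue the contributions of the fixed components along a divisor in
an abelian variety, and then extend them from the divisor.

Fix a lattice $\varOmega\subset\C$, and let $E=\C/\varOmega$. The
Weierstrass function $\sigma$ of $\varOmega$ is odd, has simple zeros
exactly on $\varOmega$, and satisfies
$\sigma(z+\omega)=\pm\exp(\omega^*(z+\omega/2))\sigma(z)$ for
$\omega\in\varOmega$. The sign is positive for $\omega\in2\varOmega$.
The quasi-period $\omega^*$ is additive in $\omega$, and Legendre's
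relation gives $\omega_1^*\omega_2-\omega_2^*\omega_1\in2\pi i\Z$.

Let $X=\hN_\C/(\hN\otimes\varOmega)\cong E^{r+1}$, and consider the
functional equations
\begin{equation}\label{theta}
\varPsi(z+\omega\lambda)\;=\;
\exp\big(\omega^*B(\lambda,z+\omega\lambda/2)\big)\,\varPsi(z)
\qquad\text{for $\omega\in\varOmega$ and $\lambda\in\hN$}.
\end{equation}
They are consistent, by Legendre's relation and Corollary \ref{even}.
Their solutions are the sections of a line bundle $\mathcal L$ on $X$,
whose Hermitian form is a positive multiple of $B(z,\bar z)$.
Similarly, the function $\varTheta=\prod\sigma(x-a)^{\mu_a}$ defines a
divisor $\mathcal C$ on $X$, whose Hermitian form corresponds to $C$.
Its inverse image in $\hN_\C$ consists of the \emph{sheets}
\[
S_{a,\omega}\;=\;\{x=a(u)+\omega\},\qquad
\text{for $a\in A$ and $\omega\in\varOmega$},
\]
with multiplicities $\mu_a$. A \emph{jet} on $S_{a,\omega}$ is a
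polynomial in $x-a(u)-\omega$, taken modulo the $\mu_a$th power, whose
coefficients are meromorphic functions of $u$.

By Lemma \ref{euler}, the restriction of $\psi^\sigma$ to $F_a$ is the
expansion of the jet
\begin{equation}\label{jet}
J_a\;=\;\pm\,\frac{\varTheta}{\xi^{\mu_a}}\;
\prod_{y'}\frac{y'}{\sigma(y')}\;\prod_{w,y}\frac{1}{\sigma(w+y)}
\end{equation}
on $S_{a,0}$, where $\pm y'$ are the formal roots of the tangent bundle
of $F_a$. Let $\mathcal Y$ be the locally finite family of hyperplanes
$\{w(u)=\omega\}$ in $N_\C$, where $\omega\in\varOmega$ and $w$ is a
weight or a non-zero element of $A-A$. The poles of $J_a$ lie on
members of $\mathcal Y$.

\begin{lem}\label{invariant}
The jet $J_a$ satisfies \eqref{theta} for every $\lambda\in\hN$ that is
parallel to $S_{a,0}$.
\end{lem}
\begin{proof}
Translation by $\omega\lambda$ fixes $\xi$, and adds elements of
$2\varOmega$ to the arguments $x-b$ and $w+y$ in \eqref{jet}. Whenever
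an argument $z'$ increases by $k\omega$, with $k$ even and non-zero,
$\sigma(z')$ is multiplied by the exponential of $\omega^*/2\omega$
times the increase in $z'^2$. On $F_a$ we have
\[
D\;=\;\sum_b\mu_b(x-b)^2-\sum_{w,y}(w+y)^2-p_1(F_a).
\]
So $J_a$ is multiplied by the exponential of $\omega^*/2\omega$ times
$D(z+\omega\lambda)-D(z)=2\omega B(\lambda,z+\omega\lambda/2)$.
\end{proof}

We may therefore use \eqref{theta} to transport the $J_a$, and obtain
one jet on every sheet.

\begin{defn}\label{regular}
This invariant family of jets is the \emph{piecewise theta function} of
$M$. It is \emph{regular} at $z\in\hN_\C$ if some holomorphic function
near $z$ induces the given jet on every sheet through $z$.
\end{defn}

\begin{prop}\label{glue}
The piecewise theta function is regular at every point.
\end{prop}
\begin{proof}
We argue in two steps.

\emph{Step 1. It is regular on $\omega_1\hN_\R$, for every primitive
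$\omega_1\in\varOmega$.} Both \eqref{theta} and \eqref{jet} are
unchanged when $z$ and $\varOmega$ are rescaled together, so we may
assume that $\omega_1=2\pi i$ and $\varOmega=2\pi i(\Z+\Z\tau)$, with
$\tau$ in the upper half-plane. Write $q=e^{2\pi i\tau}$ and
$\kappa_0=\omega_1^*/2\omega_1$. Then
$\sigma(z)=e^{\kappa_0z^2}\phi_q(z)$, where
\[
\phi_q(z)\;=\;2\sinh(z/2)\prod_{k\geq1}
\frac{(1-q^ke^z)(1-q^ke^{-z})}{(1-q^k)^2}.
\]
It follows that $\psi^\sigma=e^{\kappa_0D}\psi^{\phi_q}$, and that
$\psi^{\phi_q}=\sum_{j\geq0}q^j\psi\ch\theta_j$. Here the
$\theta_j\in K^0_T(M)$ are built from the complexified tangent bundle
and the line bundles $\eta t^{-a}$, by symmetric and exterior powers.

Let $P$ be the polynomial of degree at most $n$ in $\eta=e^x$ that
induces the jets $e^{-\kappa_0D}J_a$ at $\eta=t^a$. These jets are
given by \eqref{jet}, with $\phi_q$ in place of $\sigma$. Fix $q_0$
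with $|q|<q_0<1$, and let $q$ vary in the disc of radius $q_0$. There
is a product $\varDelta$ of factors $1-t^w$, independent of $q$, such
that $\varDelta P$ is holomorphic in $q$ and $u$, for $u$ near $iN_\R$.
By Proposition \ref{conductor}, the coefficient of every $q^j$ in $P$
lies in $R(T)[\eta]$. So all Taylor coefficients of $\varDelta P$ in
$q$ are divisible by $\varDelta$, and $P$ itself is holomorphic.

The function $e^{\kappa_0D}P$ is now holomorphic near $i\hN_\R$,
induces every $J_a$, and satisfies \eqref{theta} for $\omega=\omega_1$.
It therefore induces the correct jet on $S_{a,\omega}$ for all
$\omega\in\Z\omega_1$. No other sheets meet $i\hN_\R$.

\emph{Step 2. Reduction to Step 1.} For a finite set $I$ of sheets, let
$P_I$ be the polynomial in $x$, of degree less than their total
multiplicity, that interpolates their jets. Its coefficients are
meromorphic in $u$, with poles on members of $\mathcal Y$. If $I$
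consists of the sheets through $(x_0,u_0)$, then Weierstrass division
shows that regularity at this point is equivalent to holomorphy of
$P_I$ at $u_0$.

Suppose that this fails, so that $P_I$ has a pole along some
$Y\in\mathcal Y$ through $u_0$. Divide $I$ into classes of sheets that
coincide over $Y$. Near a point of $Y$ on no other member of
$\mathcal Y$, the Chinese remainder theorem expresses $P_I$
holomorphically in terms of the polynomials $P_{I'}$ of the classes.
So some $P_{I'}$ has a pole along $Y$. The common part of the sheets in
$I'$ over $Y$ has the form
\[
\widetilde Y\;=\;\{x=a(u)+\omega',\ w(u)=\omega\},
\]
and $I'$ is the set of all sheets through its generic point. Regularity
fails at such points. Being an open condition, it fails on the whole of
$\widetilde Y$. After a translation we may take $\omega'=0$. But
$\widetilde Y$ then meets $\omega_1\hN_\R$, where $\omega_1$ is
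primitive and $\omega\in\Z\omega_1$; this contradicts Step 1.
\end{proof}

The rank of $T$ now enters for the first time.

\begin{thm}\label{global}
If $r\geq2$, there is an entire solution $\varPsi$ of \eqref{theta}
that induces all the jets $J_a$. Its Taylor series represents
$\psi^\sigma$, and
\begin{equation}\label{onsheet}
\varPsi(0)=1,\qquad
\varPsi(a(u),u)\;=\;\pm\prod_w\sigma(w(u))^{e_a(w)}.
\end{equation}
Moreover, $D$ is positive semidefinite.
\end{thm}
\begin{proof}
The local functions provided by Proposition \ref{glue} differ by
multiples of $\varTheta$. They therefore define a section of the
restriction of $\mathcal L$ to the scheme $\mathcal C$, and the
obstruction to extending it lies in $H^1(X;\mathcal L(-\mathcal C))$.

We apply the vanishing theorem of Mumford and Kempf
\cite[Theorem 3.4.5]{bl}: if the Hermitian form of a line bundle on a
complex torus has $k$ negative eigenvalues, then its cohomology
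vanishes in degrees less than $k$. The form of
$\mathcal L(-\mathcal C)$ corresponds to $D-C=-Q$, and has at least
$r\geq2$ negative eigenvalues by \eqref{forms}. So the section extends
to $X$.

The extension $\varPsi$ agrees with $\psi^\sigma$ on every $F_a$, and
hence in $\hH$. This gives $\varPsi(0)=1$, and the second formula
follows by setting $\xi=0$ in \eqref{jet}. Finally, $\mathcal L$ has a
non-zero section, so its Hermitian form has no negative eigenvalue.
\end{proof}

\section{Rigidity}\label{rigi}

We show next that $M$ is standard whenever $D$ is degenerate, by
locating the zeros of $\varPsi$.

Let $v$ be primitive and $\zeta\in\C$. By \eqref{onsheet}, the
restriction of $\varPsi$ to $S_{a,0}$ vanishes along $\{v(u)=\zeta\}$
to order
\begin{equation}\label{order}
\begin{cases}
c_a(mv)&\text{if $\zeta$ has finite order $m$ in $E$},\\
0&\text{otherwise},
\end{cases}
\end{equation}
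and has no other zeros.

\begin{thm}\label{rigid}
Suppose that $r\geq2$, and that $D(\nu)=0$ for some non-zero
$\nu\in\hN$. Then $M$ is standard, and the defect $e_a$ is independent
of $a$.
\end{thm}
\begin{proof}
Choose $\varOmega$ so that none of its Eisenstein series $G_{2k}$
vanishes, for $k\geq2$; this excludes only countably many shapes. Since
$D$ is semidefinite, $B(\nu,-)=0$. By \eqref{theta}, $\varPsi$ is then
doubly periodic along every complex line parallel to $\nu$, and hence
constant on it. Because $A$ spans affinely, some sheet is transverse to
$\nu$. So \eqref{order} shows that the zero set of $\varPsi$ is a union
of hyperplanes
\[
\{\kappa x+v_0(u)=\zeta\},
\]
where $(\kappa,v_0)\in\Z\oplus N^*$ is primitive. By periodicity,
$\zeta$ may be altered by any element of $\varOmega$, and we regard it
as a point of $E$.

We claim that $\kappa=0$. Suppose not, and put $w_a=\kappa a+v_0$; this
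vanishes for at most one $a$. If $w_a\neq0$, write it as $kv$, with $v$
primitive and $k\geq1$. Then $\varPsi$ vanishes on the hyperplane
$\{v(u)=\zeta'\}$ of $S_{a,0}$ whenever $k\zeta'=\zeta$ in $E$. By
\eqref{order}, $\zeta$ has finite order $m$.

One solution $\zeta'$ has order $mk$, so $c_a(mw_a)>0$. Its component
at the primes dividing $m$ is another solution. By Proposition
\ref{cyclo}, the order of this component has at least two prime
factors, so $m\geq6$.

Since $c_a(mw_a)>0$, the function $e_a$ is positive on some multiple of
$mw_a$, which therefore belongs to $A-A$. Hence $mw_a$ lies in the
convex hull of $A-A$, as it also does when $w_a=0$. Choose $a,b\in A$
at maximal distance. Then
\[
6\,|a-b|\;\leq\;|mw_a-mw_b|\;\leq\;2\,|a-b|,
\]
which is absurd, and the claim follows.

None of the hyperplanes contains the origin, because $\varPsi(0)=1$. So
$\varPsi(x,0)$ has no zeros. By \eqref{theta} it has $\delta$ zeros in
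each period parallelogram, and therefore $\delta=0$. We may now take
$\nu=\epsilon$, and conclude that $\varPsi$ is independent of $x$. By
\eqref{order}, the functions $c_a$ and $e_a$ are independent of $a$.

Furthermore, $\psi^\sigma$ restricts to $\varPsi(x,0)=1$ in
$H^*(M;\C)$. As $\log(\sigma(z)/z)=-\sum_{k\geq2}G_{2k}z^{2k}/2k$,
taking logarithms in \eqref{psiphi} yields
$\sum_jy_j^{2k}=(n+1)x^{2k}$ for $k\geq2$. The same holds for $k=1$,
since $\delta=0$. These power sums determine the Pontryagin classes,
because $H^*(M;\Z)$ is torsion free.
\end{proof}

We shall use Theorem \ref{rigid} in the following form.

\begin{cria}\label{criteria}
If $r\geq2$, then each of the following implies that $M$ is standard
and that $e_a$ is independent of $a$:
\begin{enumerate}
\item[{\bf 1.}]
at some point of $A$, the exotic directions fail to span $N^*_\R$;
\item[{\bf 2.}]
three distinct points of $A$ have the same defect.
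\end{enumerate}
\end{cria}
\begin{proof}
For {\bf 1}, choose a non-zero $\lambda\in N$ that annihilates the
exotic directions at $a$. Then $D(a(\lambda),\lambda)=0$, by
\eqref{forms}.

For {\bf 2}, \eqref{forms} shows that the polynomial
$\delta a^2+\beta a$ is the same for the three points $a=a_1,a_2,a_3$.
So $\delta(a_1+a_2)+\beta$ and $\delta(a_1+a_3)+\beta$ both vanish, and
$D(\epsilon)=\delta=0$.
\end{proof}

\section{Planar sections}\label{plse}

In this section we suppose that $r\geq3$, and prove Theorem
\ref{supmain} by examining the manifolds $M_W$ for which $\dim W=2$.

By a \emph{plane} we mean an affine plane in $N^*_\R$ that is spanned
by points of $A$. A plane $W$ is \emph{uniform} if $e_a^W$ is the same
for all $a\in A\cap W$. Applying Criteria \ref{criteria} to $M_W$, as
in Remark \ref{sections}, shows that every non-uniform plane has two
properties:
\begin{enumerate}
\item[{\bf P1.}]
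each point of $A\cap W$ has at least two exotic directions parallel to
$W$;
\item[{\bf P2.}]
no three points of $A\cap W$ have the same $e_a^W$.
\end{enumerate}

Assume that a non-uniform plane exists. Since $r\geq3$, it cannot
contain $A$. Among all pairs consisting of a non-uniform plane $W$ and
a point $p\in A\setminus W$, we choose one that minimises $\dist(p,W)$.
A point $q\in A$ is \emph{nearest} if $\dist(q,W)=\dist(p,W)$, and its
orthogonal projection to $W$ is denoted by $\bar q$. The next three
lemmas lead to a contradiction.

\begin{lem}\label{kelly}
Let $q$ be nearest, $a\in A\cap W$, and $\ell$ a direction parallel to
$W$ with $e_a^\ell\neq e_q^\ell$. Then the line $L=a+\ell$ satisfies
\[
\dist(\bar q,L)\;<\;\dist(c,L)
\]
for every $c\in A\cap W$ that does not lie on $L$.
\end{lem}
\begin{proof}
Let $W'$ be the affine span of $L$ and $q$. The direction $\ell$ is
exotic at $a$ or at $q$, so $W'$ contains a third point of $A$ by Lemma
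\ref{spacing}, and is a plane in our sense. It is not uniform, and does
not contain $c$. Minimality gives $\dist(c,W')\geq\dist(q,W)$.
Computing in two ways the volume of a tetrahedron with vertices $c$,
$q$, and two points of $L$, we find that
\[
\dist(c,W')\,\dist(q,L)\;=\;\dist(q,W)\,\dist(c,L).
\]
Hence $\dist(c,L)\geq\dist(q,L)>\dist(\bar q,L)$.
\end{proof}

\begin{lem}\label{parallel}
Some direction parallel to $W$ is exotic at $p$.
\end{lem}
\begin{proof}
Suppose not. Choose $a\in A\cap W$ at maximal distance $d$ from
$\bar p$, so that $A\cap W$ has diameter at most $2d$. By {\bf P1},
there are two exotic directions $\ell_1$ and $\ell_2$ at $a$, parallel
to $W$. Lemma \ref{spacing} provides non-zero vectors $v_j\in\ell_j$
with $a+v_j\in A$ and $5|v_j|\leq2d$.

Write $\bar p-a=\alpha_1v_1+\alpha_2v_2$. Lemma \ref{kelly} applies to
both lines $a+\ell_j$; taking $c=a+v_2$ and $c=a+v_1$ respectively, it
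gives $|\alpha_2|<1$ and $|\alpha_1|<1$. So
$d<|v_1|+|v_2|\leq4d/5$, which is impossible.
\end{proof}

\begin{lem}\label{threepoints}
There are three points $a\in A\cap W$ with $e_a^W=e_p^W$.
\end{lem}
\begin{proof}
Let $\ell$ be given by Lemma \ref{parallel}, and let $s$ and $R\geq5s$
be the distances that Lemma \ref{spacing} associates to $e_p^\ell$.

Consider the lines parallel to $\ell$ that meet $A\cap W$. There are at
least three, because {\bf P1} and Lemma \ref{spacing} provide three
points on a transverse line. At most two of them contain a point $a$
with $e_a^\ell\neq e_p^\ell$. Indeed, among three such lines, two would
lie in the same closed half-plane bounded by $\bar p+\ell$. The farther
of the two would be at least as close to the other as to $\bar p$,
contrary to Lemma \ref{kelly}.

So one of these lines meets $A$ in a non-empty set $U$ on which
$e_a^\ell=e_p^\ell$. Every point of $U$ has neighbours in $U$ at
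distances $s$ and $R$; in particular, $U$ has at least three elements.
Similarly, $p+\ell$ contains points $p'$ and $p''$ of $A$ at distances
$R$ and $s$ from $p$. Both are nearest.

It remains to prove that $e_a^{\ell'}=e_p^{\ell'}$ for all $a\in U$,
where $\ell'\neq\ell$ is any other direction parallel to $W$. Let $h$
be an affine function on $W$ that is constant along $\ell'$ and
measures distance along $\ell$. For $q\in\{p,p',p''\}$, call $a\in U$
\emph{close to $q$} if $|h(a)-h(\bar q)|<s$. Apply Lemma \ref{kelly} to
$a+\ell'$, with $c$ a neighbour of $a$ at distance $s$. It shows that
\begin{equation}\label{close}
e_a^{\ell'}=e_q^{\ell'}\qquad\text{unless $a$ is close to $q$.}
\end{equation}
No point is close to both $p$ and $p'$, so we need only prove that
$e_p^{\ell'}=e_{p'}^{\ell'}$.

If some point of $U$ is close to neither, this follows from
\eqref{close}. So suppose that every point is close to $p$ or to $p'$.
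Two points at distance $R$ cannot both be close to $p'$, so some
$a\in U$ is close to $p$. Its neighbour $b$ at distance $s$ satisfies
$|h(b)-h(\bar p)|<2s$; hence $b$ is not close to $p'$, and must be
close to $p$. It follows that $h(\bar p)$ lies strictly between $h(a)$
and $h(b)$. One of $a$ and $b$ is then not close to $p''$. It is not
close to $p'$ either, so $e_{p''}^{\ell'}=e_{p'}^{\ell'}$ by
\eqref{close}. Finally, a neighbour of $a$ at distance $R$ is close to
neither $p$ nor $p''$, so $e_p^{\ell'}=e_{p''}^{\ell'}$.
\end{proof}

\begin{thm}\label{supmain}
Let a torus of rank at least three act smoothly, with finite kernel, on
a cohomology $\CP^n$. Then:
\begin{enumerate}
\item[{\bf 1.}]
the total Pontryagin class is $(1+x^2)^{n+1}$;
\item[{\bf 2.}]
the defect $e_a$ is the same for every fixed component.
\end{enumerate}
\end{thm}
\begin{proof}
The weights at a fixed point span $N^*_\R$, so $n\geq3$. Lemma
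\ref{threepoints} contradicts {\bf P2}, and therefore every plane is
uniform.

Now let $a,b\in A$, and let $\ell$ be exotic at $a$ or at $b$. By Lemma
\ref{spacing}, some plane contains $a$ and $b$ and is parallel to
$\ell$. So $e_a^\ell=e_b^\ell$, which proves {\bf 2}. Since $A$ has at
least three points, Criteria \ref{criteria}.2 give {\bf 1}.
\end{proof}

Informally, Theorem \ref{supmain}.2 says that the only way for such an
action to be exotic is that of Example \ref{petrie}: the same weights
are exchanged at every fixed point. The examples of \cite{dw} show that
the common defect need not vanish.

\section{The rank two case}\label{rtca}

When $r=2$ the set $A$ is planar, and Lemma \ref{kelly} is unavailable.
Theorem \ref{global} still applies, however, and we close by recording
its consequences.

\begin{thm}\label{ranktwo}
Let $T^2$ act smoothly, with finite kernel, on a cohomology $\CP^n$
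whose first Pontryagin class is $(n+1-\delta)x^2$. Then:
\begin{enumerate}
\item[{\bf 1.}]
$\delta$ is a multiple of $24$, and $0\leq\delta<2(n+1)$;
\item[{\bf 2.}]
the manifold is standard if and only if $\delta=0$;
\item[{\bf 3.}]
it is standard whenever $n\leq11$.
\end{enumerate}
\end{thm}
\begin{proof}
Corollary \ref{even} and Theorem \ref{global} show that
$\delta=D(\epsilon)$ is a non-negative multiple of $24$. For the upper
bound, choose $\lambda\in N_\R$ such that the values of $A$ on
$\lambda$ range from $a(\lambda)$ to $b(\lambda)=a(\lambda)+1$, for
some $a,b\in A$. Put
\[
\nu_1=(b(\lambda),\lambda)\qquad\text{and}\qquad
\nu_2=-(a(\lambda),\lambda),
\]
so that $\nu_1+\nu_2=\epsilon$. By \eqref{forms}, $D(\nu_j)<C(\nu_j)$.
Writing $h_c=c(\lambda)-a(\lambda)\in[0,1]$ and using the
semidefiniteness of $D$, we obtain
\[
\delta\;\leq\;2D(\nu_1)+2D(\nu_2)\;<\;
2\sum_{c\in A}\mu_c\big((1-h_c)^2+h_c^2\big)\;\leq\;2(n+1).
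\]
This proves {\bf 1}. Theorem \ref{rigid} with $\nu=\epsilon$ gives
{\bf 2}, and {\bf 3} follows from {\bf 1} and {\bf 2}.
\end{proof}

\begin{rems}
By Lemmas \ref{euler} and \ref{spacing}, an exotic direction at $a$
contains at least two weights of $F_a$, counted with multiplicity. So
Criteria \ref{criteria}.1 show that a $T^2$-manifold $M$ is standard as
soon as the weights at a \emph{single} fixed component are pairwise
linearly independent.

For the circle, Proposition \ref{glue} remains valid, but $Q$ need not
have two positive eigenvalues. The obstruction group of Theorem
\ref{global} may then be non-zero, and we do not know whether the
piecewise theta function is always global.
\end{rems}

\end{document}
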